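\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\tb{\mathit{tb}}
\newcommand\rot{\mathit{rot}}
\newcommand\self{\mathit{sl}}
\newcommand\lk{\mathit{lk}}
\newcommand\Pos{\mathcal{P}}
\newcommand\D{\mathcal{D}}
\newcommand\A{\mathcal{A}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}

\title{A contact mapping class group that is not finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a tight contact structure on a closed irreducible $3$--manifold whose contact mapping class group is not finitely generated. In fact a subgroup of finite index maps onto a free group of infinite rank. The manifold is assembled from exteriors of Legendrian links. The main tool is a structure theorem, modeled on the one for Legendrian satellites, that converts a smooth isotopy of these pieces into a sequence of stabilizations and destabilizations of the links.
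\end{abstract}
\maketitle

\section{Introduction}

In \cite{EV} Etnyre and V\'ertesi proved a structure theorem for Legendrian satellite knots. They follow the satellite torus through a smooth isotopy in small steps and replace it at each step by the boundary of a standard neighborhood of a Legendrian knot. All that can then happen is that a stabilization passes from one side of the torus to the other. They use this to decide when two Legendrian knots are isotopic. In this paper we remember the route taken by the stabilizations and use it as an invariant of contactomorphisms.

We first fix notation. Contact structures are positive and cooriented, and contactomorphisms preserve coorientations. The \emph{contact mapping class group} $\Gamma(M,\xi)$ of a closed contact $3$--manifold is its group of contactomorphisms modulo contact isotopy.

The smooth mapping class group of a closed orientable $3$--manifold is finitely presented \cite{HM}, and much stronger finiteness properties hold \cite{BBS}. Tight contact structures also obey strong finiteness theorems \cite{CGH}. The group $\Gamma(M,\xi)$ has been computed for the standard structures on $S^3$ \cite{El92}, on $S^1\times S^2$ \cite{DG10} and on lens spaces \cite{Min}, for Legendrian circle bundles \cite{GM}, and for overtwisted structures on $S^3$ \cite{Vo}. In all these cases it is finitely generated. Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM} found exotic elements of infinite order on connected sums. In dimension four, on the other hand, Sheridan and Smith \cite{SS} showed that a symplectic Torelli group can be infinitely generated. This raises the following questions, which to our knowledge have been open.
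\begin{enumerate}
\item Is $\Gamma(M,\xi)$ finitely generated for every closed contact $3$--manifold?
\item If not, is it at least finitely generated when $M$ is irreducible and $\xi$ is tight?
\end{enumerate}
The answer to both is no.

\begin{theorem}\label{main}
There is a tight contact structure $\xi$ on a closed, connected, irreducible $3$--manifold $M$ such that a subgroup of finite index in $\Gamma(M,\xi)$ maps onto a free group of infinite rank. In particular, $\Gamma(M,\xi)$ is not finitely generated.
\end{theorem}

So the classifying space of the contactomorphism group need not have finite type. Our manifold contains many essential tori. We do not know whether finite generation holds for atoroidal manifolds or for fillable contact structures.

We build $M$ by gluing the exterior $E$ of a Legendrian link $K$ to pieces that let stabilizations pass between specified components of $K$. Theorem~\ref{structure} describes such manifolds. Informally it says the following.

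\begin{theorem}
Suppose that, however stabilizations are passed around, the complement of all but any one component of $K$ stays tight. Then $M$ is tight. Moreover, every submanifold smoothly isotopic to $E$ lies inside a Legendrian link exterior that is reached from $E$ by passing stabilizations.
\end{theorem}

Our link has three parts. The first lies in an overtwisted $S^3$ and contains four distinguished sublinks, any one of which, if it is not stabilized, suffices to block the overtwisted disks. The other two parts lie in the tight $\#^3S^1\times S^2$ and act as logic gates. One forces at least one of the four sublinks to be held unstabilized at all times. The other allows at most two to be held at once. A contactomorphism of $M$ therefore determines a loop in the complete graph on four vertices. Going once around a certain triangle of this graph adds a layer of Giroux torsion to the complement of the sublink that is held. The number of layers acts as a counter. It must return to its initial value, so our loops lift to an infinite cyclic cover of the graph. We show that they reach cycles in infinitely many sheets of this cover.

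Besides the method of \cite{EV}, we use Colin's isotopy discretization \cite{Co97}, Honda's state traversal \cite{Ho02}, the work of Etnyre and Honda on connected sums and cables \cite{EH03,EH05}, and a theorem of Etnyre and Van Horn-Morris on fibered links \cite{EVHM}. The behavior of stabilizations in $S^1\times S^2$ that underlies our gates goes back to Ding and Geiges \cite{DG10}. The idea of controlling a reversible system by such gates is borrowed from the constraint logic of Hearn and Demaine \cite{HD}.

Section~\ref{prelim} collects the results we need on knots, open books and isotopies. Section~\ref{gluing} describes the gluing construction and proves the structure theorem. In Section~\ref{links} we construct the links, and in Section~\ref{mcg} we assemble them and prove Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

We use convex surface theory as in \cite{EH01,Ho00}, and refer to \cite{Ge} for general background. Links are oriented and their components are labeled. Equivalences of links preserve orientations and labels.

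\subsection{Legendrian and transverse links}

The transverse type and self-linking number of a Legendrian link are those of its positive push-off, so $\self=\tb-\rot$. The stabilization $S_-$ preserves the transverse type, while $S_+$ lowers $\self$ by $2$. By a \emph{stabilization} of a link we mean the result of any number, possibly zero, of these operations. If a transverse link with tight complement bounds a Seifert surface $F$, then $\self\le-\chi(F)$. This is the Bennequin inequality of \cite{El92}, applied to a slightly smaller surface.

We write $\nu(L)$ for a standard neighborhood of a Legendrian knot $L$. Slopes are measured so that longitudes are integers, and the dividing slope of $\partial\nu(L)$ is the \emph{twisting} of $L$. A \emph{stabilization layer} is the region between $\partial\nu(L)$ and $\partial\nu(L')$, where $L'\subset\nu(L)$ is a stabilization of $L$. A \emph{meridian} in a link exterior is any curve isotopic there to a meridian of the link. Its $\tb$ is computed from the spanning disk. The classification of tight structures on solid and thickened tori \cite{Gi00,Ho00} gives two facts.
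\begin{itemize}
\item A tight solid torus with two dividing curves of integer slope is a standard neighborhood $\nu(L)$. Every Legendrian knot in it that is smoothly isotopic to $L$ is a stabilization of $L$.
\item A tight collar attached to the outside of $\nu(L')$ is a stabilization layer if its outer boundary has two dividing curves of integer slope and it contains no meridian with $\tb=0$.
\end{itemize}

\begin{theorem}[Etnyre and Honda \cite{EH01,EH05}]\label{trefoil}
A Legendrian left-handed trefoil in $(S^3,\xi_{std})$ has $\tb\le-6$ and $\self\le-5$, and one representative attains both bounds. Every solid torus whose core is a left-handed trefoil can be enlarged, by adding a collar, to a standard neighborhood of a Legendrian trefoil.
\end{theorem}

\begin{theorem}[Fuchs and Tabachnikov \cite{FT}, see also \cite{DG09}]\label{ft}
Smoothly isotopic Legendrian links in a contact $3$--manifold have Legendrian isotopic stabilizations.
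\end{theorem}

We recall the Legendrian connected sum from \cite{EH03}. One removes standard balls about two points of a link and glues their boundaries. The result does not depend on the choices, a stabilization may be slid from either summand to the other, rotation numbers add, and each sum adds $1$ to the total $\tb$. The gluing sphere is \emph{standard}: it is convex, it meets the standard neighborhood of the link in two meridian disks bounded by ruling curves, and the dividing set of the remaining annulus consists of two arcs running across it. Conversely, cutting along a standard sphere and capping off exhibits a link as a connected sum. Suppose two standard spheres cobound a tight $S^2\times I$ that meets the link in two vertical arcs. Capping off this region gives a Legendrian unknot in the tight $S^3$, so the side that loses the region is destabilized and the side that gains it is stabilized in the same way. These arguments are local. They apply when the two points lie in the same manifold, and when that manifold is overtwisted.

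The next lemma is a standard argument from \cite{EH05}. Its diagrammatic counterpart is the reimbedding of patterns in \cite{EV}.

\begin{lemma}\label{ruling}
Let $\lambda$ be an integer greater than the twisting of $L$. A ruling curve of slope $\lambda$ on $\partial\nu(L)$ has the same twisting and rotation number as $L$. A link of $n$ such ruling curves on $\partial\nu(S_\pm L)$ is Legendrian isotopic, within the stabilization layer, to the result of applying $S_\pm$ to each of $n$ such curves on $\partial\nu(L)$.
\end{lemma}

\begin{proof}
Let $L$ have twisting $\lambda-k$. A ruling curve meets the dividing set $2k$ times, so its twisting is $\lambda-k$. The rotation numbers agree because a meridional ruling curve has rotation number zero.

Join the inner curves to the outer ones by $n$ disjoint convex annuli. The dividing set of each has $2k+2$ endpoints on the inner boundary and $2k$ on the outer one. No arc has both ends on the outer boundary, since this would produce a Legendrian core of $\nu(L)$ with larger twisting than $L$. So exactly one arc has both ends on the inner boundary, and the inner curve is a stabilization of the outer one within a neighborhood of the annulus. The rotation numbers determine the sign.
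\end{proof}

Consider a smooth isotopy between transverse knots $\ell_0$ and $\ell_1$. A trivialization of $\xi|_{\ell_0}$ can be carried along it either as a section of $\xi$ or as a framing of the knot. The difference between the two resulting framings of $\ell_1$ is the \emph{change in self-linking} along the isotopy. For a null-homologous link, the changes on the components add up to the change in $\self$.

\begin{lemma}\label{relsl}
In a closed, irreducible, tight contact $3$--manifold the change in self-linking depends only on $\ell_0$ and $\ell_1$.
\end{lemma}

\begin{proof}
A self-isotopy of a knot in an irreducible manifold does not change its framing \cite{Ch}. It sweeps out a singular torus, whose homology class has Thurston norm zero \cite{Ga}. The Euler class of a tight structure vanishes on such a class \cite{El92}, so the trivialization of $\xi$ is unchanged too.
\end{proof}

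\subsection{Giroux torsion and open books}

To \emph{insert a layer} along a pre-Lagrangian torus is to cut along it and glue in $(T^2\times[0,2\pi],\ker(\cos t\,dx-\sin t\,dy))$. This does not change the homotopy class of the plane field relative to the complement of a neighborhood of the torus. If the torus is compressible the result is overtwisted, since one of the inserted tori has a closed leaf bounding a compressing disk.

Consider a positive transverse Hopf link with tight complement. The slopes of convex tori separating its components rotate monotonically from one component to the other. The total angle is an invariant, and it is additive under cutting along such a torus \cite{Gi00,Ho00}. We write this angle as $\pi/2+2\pi n$ and call $n$ the \emph{level} of the link. Inserting a layer along an incompressible torus raises the level by one.

\begin{theorem}[Eliashberg \cite{El89}]\label{ot}
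Let $V\subset S^3$ be a solid torus. Two contact structures that agree near $V$, are overtwisted outside $V$, and are homotopic as plane fields relative to $V$ are isotopic relative to $V$.
\end{theorem}

\begin{theorem}[Colin \cite{Co99}]\label{colin}
A contact structure that is universally tight on the complement of an incompressible pre-Lagrangian torus is universally tight.
\end{theorem}

In particular, a universally tight link complement stays universally tight when layers are inserted along disjoint incompressible tori.

\begin{theorem}[Etnyre and Van Horn-Morris \cite{EVHM}]\label{evhm}
Let $\Lambda$ be a transverse link with tight complement in a closed contact $3$--manifold. Suppose it is fibered with fiber $F$ and $\self(\Lambda)=-\chi(F)$. Then, up to isotopy through contact structures transverse to $\Lambda$, the contact structure is obtained from the one supported by the open book $(\Lambda,F)$ by inserting layers along a possibly empty collection of disjoint incompressible tori in the complement of $\Lambda$.
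\end{theorem}

The supported structure is itself unique up to such an isotopy \cite{Gi02}, and its binding satisfies $\self=-\chi(F)$.

\begin{theorem}[Pavelescu \cite{Pa}]\label{braid}
Given a supporting open book, every transverse link is transversely isotopic to a closed braid. Braid isotopies and positive Markov moves preserve the transverse type.
\end{theorem}

\subsection{Isotopies of surfaces and links}

The following form of isotopy discretization comes from \cite{Co97}.

\begin{lemma}\label{zigzag}
Let $\Sigma$ be a compact, properly embedded, cooriented surface and $\psi_t$ an ambient isotopy. There are surfaces $\Sigma=\Sigma_0,\Sigma_1,\dots,\Sigma_{2n}=\psi_1(\Sigma)$ such that $\Sigma_{2k+1}$ is a parallel copy, on the positive side, of both $\Sigma_{2k}$ and $\Sigma_{2k+2}$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be a positive push-off of $\Sigma$. For a fine subdivision $t_k$ of $[0,1]$ take $\Sigma_{2k}=\psi_{t_k}(\Sigma)$ and $\Sigma_{2k+1}=\psi_{t_k}(\Sigma')$.
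\end{proof}

In the next lemma all isotopies fix the boundary.

\begin{lemma}\label{factor}
Let $L,L_1,L_2$ be disjoint links in a compact $3$--manifold. Let $G_0,G_1,G_2$ be the groups of diffeomorphisms that are isotopic to the identity through diffeomorphisms preserving $L,L_1,L_2$, respectively. If $f$ is isotopic to the identity and $f(L)$ misses $L_2$, then $f=g_2g_1g_0$ with $g_i\in G_i$.
\end{lemma}

\begin{proof}
Choose an isotopy $f_t$ from the identity to $f$ during which $f_t(L)$ crosses $L_2$ generically, finitely many times. Between crossings $f_t$ stays in one double coset $G_2f_tG_0$, by isotopy extension. At a crossing, a representative $f_t$ is replaced by $uf_t$. Here $u$ is isotopic to the identity within a ball $b$ that is a regular neighborhood of an arc joining $f_t(L)$ to $L_2$.

Suppose $f_t=g_2g_1g_0$. Then $b'=g_2^{-1}(b)$ is a regular neighborhood of an arc joining $g_1(L)$ to $L_2$. Both of these links miss $L_1$. So we can perturb the arc off $L_1$ and shrink $b'$ toward it. This gives $h$, isotopic to the identity through diffeomorphisms preserving $g_1(L)$ and $L_2$, with $h(b')\cap L_1=\emptyset$. With $u'=g_2^{-1}ug_2$ we have
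\[
uf_t=(g_2h^{-1})\,(hu'h^{-1}g_1)\,(g_1^{-1}hg_1g_0)\in G_2G_1G_0.\qedhere
\]
\end{proof}

\section{Gluing Legendrian link exteriors}\label{gluing}

\subsection{The construction}

A \emph{position} $\Pos$ consists of the following data, taken up to contactomorphism.
\begin{itemize}
\item A Legendrian link $K$ in a closed, possibly disconnected, contact $3$--manifold $Y$.
\item A partition of the components of $K$ into cyclically ordered \emph{classes}.
\item For each class, two Legendrian left-handed trefoils, its \emph{hub} and its \emph{cap}, each in its own copy of $(S^3,\xi_{std})$.
\end{itemize}

Form the connected sum of every component of $K$ with the hub of its class, at points of the hub that occur in the given cyclic order. This gives a Legendrian link $\Pi$ with one component per class. Let $W$ be the exterior of $\nu(\Pi)$. Glue to each boundary torus of $W$ the exterior of the corresponding cap, matching meridians with meridians and dividing curves with dividing curves. The result is a closed contact manifold $M(\Pos)$.

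A stabilization layer removed from one side of a gluing torus becomes a stabilization layer on the other side. There are two gluing maps, differing by $-\mathrm{id}$, and they match the signs of the stabilizations in opposite ways. We use the one that matches $S_+$ with $S_+$.

The union of a thin standard neighborhood of $K$ with the balls used in the sums is, after rounding corners, again a standard neighborhood of $K$. Its exterior $E$ is a submanifold of $M(\Pos)$. The complement of $E$ has one component for each class, which we call a \emph{junction}. A junction is the union of two trefoil exteriors and a product of a planar surface with a circle, and the circle fibers are meridians.

\begin{definition}
Two positions differ by a \emph{step} if one is obtained from the other either by removing stabilizations from components of $K$ and adding the same stabilizations to their hubs, or by removing stabilizations from hubs and adding them to the corresponding caps.

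A \emph{decomposition} of a contact manifold $M$ is a contactomorphism $\sigma\colon M(\Pos)\to M$. We write $E_\sigma=\sigma(E)$. A \emph{chain} is a sequence of decompositions in which consecutive positions differ by a step, and consecutive submanifolds $E_\sigma$ are nested and differ by the corresponding stabilization layers.
\end{definition}

In every step one of the two links $K$ is a stabilization of the other, and it is the one with the larger exterior. Any sequence of steps of the first kind is realized by a chain, starting from any decomposition with the given initial position. Indeed, one slides the stabilizations next to the connected sum spheres and replaces these spheres by parallel ones on the other side of the stabilizations.

\subsection{The structure theorem}

\begin{theorem}\label{structure}
Suppose that every position obtained from $\Pos$ by a sequence of steps has the following property.
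\begin{itemize}
\item[$(*)$] For each component $z$ of $K$, the complement of $K\setminus z$ in $Y$ is tight.
\end{itemize}
Let $M=M(\Pos)$ and let $\sigma_0$ be the identity. If $E'\subset M$ is ambient isotopic to $E_{\sigma_0}$, then there is a chain $\sigma_0,\dots,\sigma_n$ such that $E'$ is obtained from $E_{\sigma_n}$ by removing a collar of its boundary. Moreover, $M$ is tight.
\end{theorem}

\begin{proof}
We first move the connected sum spheres, and then the tori bounding the cap exteriors.

\smallskip\noindent\emph{Moving the spheres.}
Let $\sigma$ be the end of a chain starting at $\sigma_0$. Regard its piece $W$ as a subset of $M$, and let $\A\subset W$ be the annuli cut out by the spheres. Let $\A'$ be isotopic to $\A$ in $W$, with ruling curves as boundary. We claim that the chain can be extended, keeping $W$ fixed, to a decomposition whose annuli are a small perturbation of $\A'$.

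We may assume the isotopy preserves the meridional ruling of $\partial W$. Apply Lemma~\ref{zigzag}, coorienting the annuli toward the hubs. Suppose one system in the resulting sequence belongs to a decomposition. The next system lies either in the exterior of $K$ or in the exteriors of the hubs. By $(*)$, these exteriors are tight and contain no meridian with $\tb=0$.

Make the new annuli convex. Their dividing sets have two endpoints on each boundary component and no contractible curves. If the two arcs did not run across an annulus, we could Legendrian realize its core as a meridian with $\tb=0$. So the new spheres are standard. The region between an old sphere and the new one meets a single component of $K$, or a hub, and so it is tight by $(*)$. The two decompositions therefore differ by a step of the first kind, and the claim follows by induction. No final perturbation is needed if $\A'$ is already standard.

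An overtwisted disk or a meridian in $W$ can be smoothly isotoped off the annuli. By the claim it then lies in the exterior of $K$ or of a hub for some decomposition. Hence $W$ is tight and contains no meridian with $\tb=0$.

\smallskip\noindent\emph{Thickening.}
Let $W'$ be obtained from $W$ by removing any collar. We show that a further collar can be removed so that the total collar is a union of stabilization layers.

For each class, $W'$ contains an isotopic copy $F$ of the trefoil exterior of the hub, with an annulus joining a meridian of $F$ to a meridian on $\partial W'$. We take these disjoint for different classes. By the claim above, $F$ lies on the hub side of some decomposition. So it embeds in $(S^3,\xi_{std})$ as the complement of a solid torus whose core is a left-handed trefoil. By Theorem~\ref{trefoil}, $F$ contains the boundary of a standard neighborhood, and hence a Legendrian meridian $\gamma$ with $\tb=-1$.

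Enlarge the collar along an annulus until its boundary torus contains $\gamma$. Make this torus convex while fixing $\gamma$. Its dividing curves are essential, since $W$ is tight. They are not meridional, since $W$ has no meridian with $\tb=0$. They meet $\gamma$ twice, so there are two of them and their slope is an integer. The collar is therefore a stabilization layer.

Let $W''$ be what remains of $W$. It is the exterior of a link $\Pi''$ of which $\Pi$ is a stabilization. Since $W''$ is tight and has no meridian with $\tb=0$, we can find standard annuli in it in the given isotopy class. We may place the stabilizations on the hubs, so that these annuli extend to standard annuli in $W$. By the claim the chain extends to the decomposition with these annuli. One step of the second kind then leads to a decomposition with piece $W''$.

\smallskip\noindent\emph{Moving the tori.}
Let $\psi_t$ be an ambient isotopy such that $\psi_1(E_{\sigma_0})$ contains $E'$ as the complement of a collar. Apply Lemma~\ref{zigzag} to $\Sigma_0=\partial W$, cooriented into $W$. We extend the chain inductively so that its tori are parallel to $\Sigma_k$, lying on the cap side of $\Sigma_k$ (or equal to it) for even $k$ and on the other side for odd $k$.

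If $k$ is even, then $\Sigma_{k+1}$ cuts a collar off the current $W$, and we thicken as above. If $k$ is odd, then $\Sigma_{k+1}$ cuts a collar off the current cap exteriors. By Theorem~\ref{trefoil} this collar lies in a union of stabilization layers. Transferring them to $W$ is a step of the second kind. Throughout, the annuli stay in the isotopy class carried along by $\psi_t$.

At the end, the current $W$ is the union of a collar and the image under $\psi_1$ of the original $W$. Extend the images of the original annuli across this collar and move the spheres there. The resulting decomposition has the required property.

Finally, any overtwisted disk lies in some submanifold isotopic to $E_{\sigma_0}$, and hence in some $E_{\sigma_n}$. This contradicts $(*)$.
\end{proof}

\section{The links}\label{links}

\subsection{Gates}

Take six points $p_1,q_1,p_2,q_2,p_3,q_3$, in this order, on the Legendrian unknot $U$ with $\tb=-1$. Form the connected sum at each pair $p_i,q_i$. This gives a link $D=D_0\cup\dots\cup D_3$ in the tight $Y_0=\#^3S^1\times S^2$. The spanning disk of $U$ becomes a four-holed sphere, and $\self(D)=2$. The Euler class of $Y_0$ vanishes, so $\self$ does not depend on the Seifert surface. Thus every Legendrian link smoothly equivalent to $D$ has $\self\le2$. The exterior of $D$ is the product of a four-holed sphere and a circle, with meridians as fibers.

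Applying $S_+$ to any one component of $D$ gives the same link up to contactomorphism, namely the corresponding self-sum of $S_+U$.

Fix integers $n_0,\dots,n_3\ge2$. For $m\in\{0,1\}^4$ let $C_m$ consist of $n_j$ ruling curves on $\partial\nu(D_j)$ for each $j$, of slope $2-m_j$ more than the twisting of $D_j$. The curves on $\partial\nu(D_j)$, labeled in cyclic order, form the $j$th \emph{group}. We call $C_m$ a \emph{gate}. Let $S^{(j)}$ denote the operation of applying $S_+$ to every curve in the $j$th group, and let $e_0,\dots,e_3$ be the standard basis of $\Z^4$.

\begin{lemma}\label{gate}
A sublink of $C_m$ with one component in each group is smoothly equivalent to $D$ and has $\self=2$. If $m-e_j=m'-e_i$, then $S^{(j)}C_m$ and $S^{(i)}C_{m'}$ are contactomorphic.
\end{lemma}

\begin{proof}
Both statements follow from Lemma~\ref{ruling}. For the second, each link is built from the self-sum of $S_+U$ by taking ruling curves whose slopes exceed the twistings by the entries of $(2,2,2,2)-m+e_j$.
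\end{proof}

\subsection{Fibered links in an overtwisted sphere}

Let $\eta_n$ be obtained from $\xi_{std}$ by inserting $n$ layers along the Clifford torus, and put $\eta=\eta_1$. Let $O$ and $H$ be the Hopf fibers at the cores of its two sides. Hopf fibers near $O$ or $H$ are transverse to every $\eta_n$ and have $\self=-1$. The complement of $O\cup H$ is universally tight and has level $n$.

Let $V$ be a small neighborhood of $O$. By Theorem~\ref{ot} there is a contactomorphism $f\colon(S^3,\eta_2)\to(S^3,\eta)$ that is smoothly isotopic to the identity relative to $V$. Choose Hopf fibers $H',B_1,B_2,B_3$ near $H$ and set
\[
L=H\cup H',\qquad L'=f(L).
\]
After composing $f$ with a small contact isotopy, the seven knots $H,H',f(H),f(H')$, $B_1,B_2,B_3$ are disjoint. We call them \emph{cores}. In $\eta$, each core has $\self=-1$ and forms with $O$ a Hopf link with universally tight complement. The level is $2$ for the components of $L'$ and $1$ for the other cores.

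Choose an open book supporting $\eta$ with connected binding $X$. By Theorem~\ref{braid}, after moving the open book by a contact isotopy, we may assume that $O$ and the cores form a closed braid. Write $\omega(z)=\lk(z,X)$, which is positive on the braid. Using positive Markov moves we arrange that
\begin{equation}\label{linking}
\omega(z)>1,\qquad \omega(z)\ne\omega(z'),\qquad \omega(z)>\omega(O)\,|\lk(z,z')|
\end{equation}
for all distinct cores $z,z'$.

Choose thin round neighborhoods $V_0\subset\operatorname{int}V_1\subset V$ of $O$ that miss $X$. Let $O'\subset\operatorname{int}V_0$ be a Hopf fiber so close to $O$ that it too is braided. Put $P=O\cup O'$, and let $\beta$ be the union of $P$ and the cores.

Let $\eta^+$ be obtained from $\eta$ by inserting a layer in $V_1\setminus V_0$. A radial diffeomorphism, equal to the identity on $V_0$ and near $L$, identifies $\eta^+$ with $\eta_2$. So from now on we regard $f$ as a contactomorphism $(S^3,\eta^+)\to(S^3,\eta)$ that takes $L$ to $L'$ and is smoothly isotopic to the identity relative to $V_0$.

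\begin{lemma}\label{axes}
There are an integer $r\geq 2$ and $3r$ transverse longitudes of $X$, which we call \emph{axes}, that lie outside $V_1$, have pairwise linking number $1$, and satisfy the following.
\begin{enumerate}
\item The union of any sublink of $\beta$ with at least $r$ axes is the binding of an open book supporting $\eta$.
\item The complement of $o\cup z$ is universally tight for every $o\in\{O,O'\}$ and every core or axis $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the fibration of the open book. Represent the braid by a monodromy that permutes standard disks about marked points of the page. The Thurston--Winkelnkemper construction \cite{Ge} gives a supporting form $\alpha$ whose Reeb field $R$ has $\beta$ as a union of closed orbits, with a product flow near $\beta$. Near $X$ it is $\alpha=(2-\rho^2)\,d\phi+\rho^2d\theta$, where $\phi$ is the coordinate along $X$.

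We may assume $\ker\alpha=\eta$. Indeed, in Giroux's proof of uniqueness \cite{Gi02}, two supporting forms are joined by adding a large multiple of $d\theta$, cut off near $X$, and interpolating linearly. The braid and $X$ stay transverse along this path, so Gray stability applies relative to them.

Off $X$ we have $d\theta(R)\ge\varepsilon>0$. Near $X$ we have $R=\frac12(\partial_\phi+\partial_\theta)$, and $\zeta=\rho e^{i(\theta-\phi)}$ is invariant under the flow. The axes will be orbits $\zeta=\zeta_a$ with $\zeta_a$ small. For a set $I$ of axes, define a circle-valued function near $X$, off these axes, by
\[
u_I=|I|\,\phi+\sum_{a\in I}\arg(\zeta-\zeta_a).
\]
For larger $|\zeta|$ the difference $u_I-|I|\theta$ is a real-valued function of $\zeta$. Cutting it off by a function of $|\zeta|$ extends $u_I$ over the rest of $S^3$ with $du_I(R)\ge|I|\varepsilon$.

For a sublink $\beta'$ of $\beta$, choose a circle-valued function $u'$ on its complement that, near each component, is the meridional angle plus a smooth function. Then $du'(R)$ is bounded. So there is an $r$, independent of $\beta'$, such that $d(u_I+u')(R)>0$ whenever $|I|\ge r$. Thus $u_I+u'$ defines an open book whose pages are positively transverse to $R$ and whose binding is tangent to $R$. This proves (1).

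We already know (2) for cores, since $O'$ is a transverse push-off of $O$. For an axis $z$, the flow of $R$ preserves the complement of $o\cup z$, and $du_{\{z\}}(R)\ge\varepsilon$ there. So the universal cover is $\R^2\times\R$ with a form $dt+\lambda$, where $d\lambda$ is an area form on $\R^2$. Every compact subset of this cover embeds in the standard $\R^3$, so it is tight.
\end{proof}

For $j=1,2,3$, let $L_j$ be the union of $B_j$ and $r$ axes, with different axes for different $j$. Put $L_{23}=L_2\cup L_3$. We have six \emph{model links}
\[
\Lambda_{01}=P\cup L\cup L_1,\qquad \Lambda_{0j}=P\cup L'\cup L_j\ \ (j=2,3),\qquad \Lambda_{ij}=P\cup L_i\cup L_j\ \ (1\le i<j\le3).
\]
Each is the binding of an open book supporting $\eta$. We call $L$ or $L'$ \emph{mode} $0$, and $L_j$ \emph{mode} $j$. For a component $z$ of $P$ or of a mode, $\bar s(z)$ denotes its self-linking number in the models.

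\begin{lemma}\label{tori}
Let $T$ be a torus in the complement of a model link with modes $i$ and $j$, in either order. Suppose $T$ is incompressible in the complement of $o\cup z$ for every component $o$ of $P$ and $z$ of mode $i$. Then the same holds for mode $j$.
\end{lemma}

\begin{proof}
Mode $i$ contains a core $h$. Since $O\cup h$ is a Hopf link, $T$ is a Heegaard torus, and $h$ and $O$ are cores of its two sides. Let $N$ be the side containing $h$. By incompressibility, $O'$ is outside $N$ and all of mode $i$ is inside $N$. For knots $y$ inside and $y'$ outside $N$ we have
\begin{equation}\label{wind}
\lk(y,y')=\lk(y,O)\,\lk(h,y').
\end{equation}

First, $N$ contains an axis. This is clear if $i\ne0$. If $i=0$, take $y$ to be the other core in mode $0$. An axis $y'$ outside $N$ would give $\omega(y)=\omega(h)$, contrary to \eqref{linking}.

Now let $y$ be an axis in $N$, and suppose a component $y'$ of mode $j$ is outside $N$. If $y'$ is a core, then \eqref{wind} reads $\omega(y')=\omega(O)\lk(h,y')$. If it is an axis, it reads $1=\omega(O)\omega(h)$. Both contradict \eqref{linking}.

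So mode $j$ lies in $N$. Each of its components links $O$, and each component of $P$ links $h$. They therefore have nonzero winding numbers on their respective sides of $T$, which proves the lemma.
\end{proof}

\subsection{Raising the level}

We now pass to Legendrian approximations, keeping the same letters and the relation $L'=f(L)$.

\begin{lemma}\label{pump}
For suitable approximations there are an integer $N\ge1$ and Legendrian links $L^\flat,L_1^\flat,L_{23}^\flat$ in $(S^3\setminus V_0,\eta)$, with $L_{23}^\flat$ outside $V_1$, having the following property. Let $S$ denote the operation $S_+^N$ applied to every component. Then there are Legendrian isotopies in $S^3\setminus V_0$
\begin{align}
SL\cup L_{23}^\flat&\simeq L^\flat\cup SL_{23} &&\text{in the complement of }L_1,\label{I1}\\
L^\flat\cup SL_1&\simeq SL'\cup L_1^\flat &&\text{in the complement of }L_{23},\label{I2}\\
L_1^\flat\cup SL_{23}&\simeq f(SL_1\cup L_{23}^\flat) &&\text{in the complement of }L'.\label{I3}
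\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{factor} to $L,L_1,L_{23}$ in the exterior of $V_0$, and write $f=g_2g_1g_0$. Let $L^\flat$, $L_1^\flat$ and $L_{23}^\flat$ be Legendrian approximations of $g_1(L)$, $g_2(L_1)$ and $g_1^{-1}(L_{23})$, the last one pushed out of $V_1$ first. Then \eqref{I1} and \eqref{I2} hold smoothly, by the isotopies for $g_1$ and $g_2$. The isotopy for $g_0$, followed by $g_2g_1$, shows that \eqref{I3} holds smoothly.

The sum $\tb+\rot$ is odd for every Legendrian knot in a contact $S^3$. So, after stabilizing the new links and negatively stabilizing the old ones, we may assume for some $N$ that the components of $L^\flat,L_1^\flat,L_{23}^\flat$ have the same $\tb$ and $\rot$ as those of $SL,SL_1,SL_{23}$. The map $f$ preserves $\tb$ and $\rot$ for knots outside $V_1$, since $\eta^+$ and $\eta$ are homotopic relative to such knots. Thus corresponding components on the two sides of each formula have equal classical invariants.

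By Theorem~\ref{ft} the formulas hold after further stabilization. Equality of the invariants forces the same stabilizations on both sides. Adding more, we may use one operation $S_+^aS_-^b$ on all the moving components. Now replace $N$ by $N+a$, apply $S_+^aS_-^b$ to the three new links, and apply $S_-^b$ to the old ones within thin neighborhoods.
\end{proof}

Let $\eta^{(n)}$ be obtained from $\eta$ by inserting $n$ layers in $V_0$, between $P$ and $\partial V_0$. Define
\[
K_n=P\cup L\cup SL_1\cup L_{23}^\flat\subset(S^3,\eta^{(n)}).
\]
The isotopies in Lemma~\ref{pump} avoid $V_0$, so they are available in every $\eta^{(n)}$. A layer in $V_1\setminus V_0$ can be moved radially into $V_0$. Hence $f$ gives a contactomorphism
\begin{equation}\label{shift}
K_{n+1}\cong P\cup L'\cup f(SL_1\cup L_{23}^\flat)\subset(S^3,\eta^{(n)}).
\end{equation}

All the $K_n$ have the same smooth type, and their components outside $P$ are divided into modes $0,1,2,3$. By \eqref{I1} and \eqref{I2}, the union of $P$ with modes $i$ and $j$ is smoothly equivalent to $\Lambda_{ij}$.

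\begin{definition}
Consider a Legendrian link of this smooth type in a contact $S^3$. Mode $j$ is \emph{full} if every component $z$ of $P$ and of mode $j$ has $\self(z)\ge\bar s(z)$. It is \emph{good} if it is full and, for every component $o$ of $P$ and $z$ of mode $j$, the transverse push-off of $o\cup z$ has tight complement. The \emph{level} of a good mode is the level of the Hopf link formed by $O$ and its core. For mode $0$ we use the core corresponding to $H$.
\end{definition}

In $K_0$, mode $0$ is good and no other mode is full. For $i,j\in\{0,1,2,3\}$ set
\[
d(2,0)=d(3,0)=1,\qquad d(0,2)=d(0,3)=-1,\qquad d(i,j)=0\ \text{otherwise}.
\]

\begin{proposition}\label{spread}
Suppose mode $i$ is good. Then $\self(z)=\bar s(z)$ for every component $z$ of $P$ and of mode $i$. Every other full mode $j$ is good, and its level exceeds that of mode $i$ by $d(i,j)$.
\end{proposition}

\begin{proof}
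In the models, the union of $P$ and mode $i$ attains the Bennequin bound. For $i\ne0$ this follows from Lemma~\ref{axes}. For $i=0$ it is the $(4,4)$ torus link with $\self=8$. The corresponding sublink of our link has tight complement, so none of its components can exceed $\bar s$.

Now let $j\neq i$ be full. The transverse push-off of the union of $P$ with modes $i$ and $j$ is fibered and has tight complement. Its self-linking number is at least that of $\Lambda_{ij}$, so it attains the Bennequin bound. By Theorem~\ref{evhm}, it is contactomorphic to $\Lambda_{ij}$ in a structure obtained from $\eta$ by inserting layers along disjoint tori.

Since mode $i$ is good, these tori satisfy the hypothesis of Lemma~\ref{tori}. So they are incompressible in the complement of each $o\cup z$ with $z$ in mode $j$. By Lemma~\ref{axes} and Theorem~\ref{colin}, mode $j$ is good. Each inserted layer raises both levels by one, so their difference is the same as in the model. That difference is $d(i,j)$.
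\end{proof}

\section{The contact mapping class group}\label{mcg}

\subsection{The manifold}

We define positions $\Pos_n$ in which the link is the disjoint union of $K_n$ and two gates, each in its own copy of $Y_0$. The first gate is $C=C_{(0,1,1,1)}$. Its $j$th group consists of one curve $a_j$ together with $N$ curves for each component of mode $j$. The second gate is $C'=S^{(1)}C_{e_0+e_1}$. Its $j$th group consists of one curve $a_j'$ and two \emph{spare} curves. The classes are as follows.
\begin{itemize}
\item Each component of a mode forms a class with its $N$ curves in $C$.
\item Each pair $\{a_j,a_j'\}$ is a class.
\item Each component of $P$, and each spare curve, is a class by itself.
\end{itemize}
All hubs and caps have $\tb=-6$ and $\self=-5$, except that $S_+$ is applied once to the hubs of the two spare curves in group $0$. Let
\[
(M,\xi)=M(\Pos_0).
\]

To keep track of positive stabilizations we give each knot $z$ an \emph{offset} $x(z)$. For components of $K_0$ and for the trefoils it is $(\self(z)-\bar s(z))/2$, where $\bar s=-5$ for a trefoil. In $C$, curves in group $0$ have offset $0$ and the others have offset $1$. In $C'$, curves in group $0$ have offset $1$ and the others have offset $0$. Along a sequence of steps, we lower the offset by one for each $S_+$ added and raise it by one for each $S_+$ removed.

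The following hold at every stage of such a sequence.
\begin{enumerate}
\item[(a)] The offsets in a class, together with those of its hub and cap, sum to $1$ for the classes $\{a_j,a_j'\}$ and to $0$ for all others.
\item[(b)] Hubs and caps have offset at most $0$.
\item[(c)] Choose one curve in each group of a gate. The sum of their offsets is at most $3$ for $C$ and at most $2$ for $C'$.
\end{enumerate}
Indeed, (a) is true initially and is preserved by steps, and (b) is Theorem~\ref{trefoil}. For (c), by Lemma~\ref{gate} the chosen sublink has $\self=2-2(3-\sum x)$ in $C$ and $\self=2-2(2-\sum x)$ in $C'$, and $\self\le2$.

Say that $j$ is \emph{held} if every curve in the $j$th group of $C$ has offset at most $0$.

\begin{lemma}\label{held}
At every stage of a sequence of steps starting at $\Pos_0$ the following hold.
\begin{enumerate}
\item Some $j$ is held. If $j$ is held, then mode $j$ is good and $x(a_j')\ge1$. Spare curves have offset at least $0$.
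\item If $i$ is held at one stage and $j$ at the next, then the later level of mode $j$ exceeds the earlier level of mode $i$ by $d(i,j)$.
\item The twisting of each curve of $C'$ is bounded above, independently of the sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
By (c) some $j$ is held. By (a) and (b), mode $j$ is then full, $x(a_j')\ge1$, and spare curves have nonnegative offset.

We show by induction that some mode is good. Proposition~\ref{spread} then implies that all full modes are good. If a step destabilizes the link in $S^3$, a good mode stays good, because an overtwisted disk missing a link also misses a small stabilization of it.

Suppose instead that the step stabilizes the link, and let $j$ be held after the step. Then mode $j$ was full before the step. By Proposition~\ref{spread} it was good, with all its self-linking numbers equal to $\bar s$. So no positive stabilization was applied to it or to $P$. Their transverse type is unchanged, and mode $j$ is still good. This proves (1).

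For (2), both modes are good in the less stabilized of the two links. As we just saw, a mode that is good in both links has the same transverse type in both. Now apply Proposition~\ref{spread}.

For (3), the total twisting of a class with its hub and cap is constant. By Theorem~\ref{trefoil}, the twisting of a spare curve is therefore bounded below. Every curve of $C'$ cobounds an annulus with a spare curve. By the Bennequin inequality in $Y_0$, their twistings relative to this annulus have sum at most $0$.
\end{proof}

Both $P$ and each mode have at least two components. So if some mode is good, every component of the link in $S^3$ is avoided by some pair $o\cup z$ with tight complement. Since $Y_0$ is tight, property $(*)$ holds. Thus Theorem~\ref{structure} applies, and $\xi$ is tight.

\subsection{A homomorphism to a free group}

Write $E_0=E_{\sigma_0}$, and let $\D$ be the space of submanifolds of $M$ ambient isotopic to $E_0$.

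\begin{lemma}\label{topology}
The manifold $M$ is irreducible and $\D$ is simply connected. The classes in $\Gamma(M,\xi)$ that preserve $\D$, preserve each boundary torus of $E_0$ up to isotopy, and act trivially on its homology form a subgroup $\Gamma_0$ of finite index.
\end{lemma}

\begin{proof}
The exterior of a gate is a union of products of planar surfaces with circles. In the products adjacent to its boundary the fibers are longitudes. Every component of $K_0$ outside $P$ links both $O$ and $O'$, and these link each other, so $K_0$ is not split. Thus the link exteriors and the junctions are irreducible with incompressible boundary, and $M$ is irreducible.

The same linking numbers show that a sphere meeting $K_0$ in two points has all other components on one side. It cannot cut off a local knot, because the cores and $O,O'$ are unknotted and each axis has a parallel copy in its own mode. So the exterior of $K_0$ has no essential meridional annulus. It follows that the meridional fibration of a junction does not extend across any boundary torus of $E_0$. These tori therefore belong to the JSJ decomposition of $M$ \cite{JS,Jo}.

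A subgroup of finite index thus preserves $E_0$ and each of its boundary tori up to isotopy. It preserves the meridians, which are the fibers of the junctions. It also preserves a second slope on each torus: the Seifert fiber on the side of a gate, or the Seifert longitude for $K_0$. So it acts by $\pm1$ on the homology of each torus, and $\Gamma_0$ has finite index.

In an irreducible $3$--manifold, the space of surfaces isotopic to an incompressible torus that is not a fiber is contractible \cite{Ha,Iv}. Applying this to the tori of $\partial E_0$ one at a time shows that $\D$ is simply connected.
\end{proof}

For each curve $c$ of $C'$, fix an integer slope $\lambda_c$ exceeding the bound in Lemma~\ref{held}. Given $E\in\D$, a \emph{$c$--longitude for $E$} is a transverse knot in $M\setminus E$ that is isotopic there to a push-off of the curve of slope $\lambda_c$ on the boundary torus corresponding to $c$.

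All $c$--longitudes are smoothly isotopic in $M$. By Lemma~\ref{relsl} we can define a function $x$ on them whose differences are half the change in self-linking. We normalize it so that on the transverse push-off of a ruling curve of $\partial E_0$ it equals the initial offset of $c$.

For a decomposition $\sigma$ in a chain starting at $\sigma_0$, let $\D_\sigma\subset\D$ consist of the submanifolds obtained from $E_\sigma$ by removing a collar. These sets are path connected, and those of consecutive decompositions intersect. By Theorem~\ref{structure} they cover $\D$.

\begin{lemma}\label{longitudes}
\hfill
\begin{enumerate}
\item If $E\in\D_\sigma$, then for each $c$ there is a $c$--longitude $\ell$ for $E$ such that $x(\ell)$ is the offset of $c$ in $\sigma$.
\item Choose one curve in each group of $C'$, and let $\ell_0,\dots,\ell_3$ be corresponding longitudes for a single $E\in\D$. Then $\sum x(\ell_j)\le2$.
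\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the transverse push-off of a ruling curve of slope $\lambda_c$ on $\partial E_\sigma$. By Lemma~\ref{ruling}, at each step of the chain this curve is stabilized or destabilized in the same way as $c$.

For (2), note that the four knots lie in different components of $M\setminus E$. So we can add a collar to $E$ that contains them as standard parallel curves. By Theorem~\ref{structure} the enlarged submanifold lies in some $\D_\sigma$. The $\ell_j$ then lie in the copy of $Y_0$ containing the second gate of $\sigma$. Within $E_\sigma$ they are isotopic, as a link, to the four ruling curves from (1). Those have the classical invariants of the four chosen curves. Hence the link $\bigcup\ell_j$ is smoothly equivalent to $D$ and has $\self=2-2(2-\sum x(\ell_j))$ in $Y_0$. This is at most $2$.
\end{proof}

For $j=0,\dots,3$ define the open set
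\[
U_j=\{E\in\D : \text{there is an $a_j'$--longitude $\ell$ for $E$ with } x(\ell)\ge1\}.
\]

\begin{lemma}\label{cover}
If $j$ is held in $\sigma$, then $\D_\sigma\subset U_j$. The sets $U_j$ cover $\D$, no three of them intersect, and each is preserved by every contactomorphism representing an element of $\Gamma_0$.
\end{lemma}

\begin{proof}
The first two statements follow from Lemmas~\ref{held} and~\ref{longitudes}(1). The same lemmas show that every $E\in\D$ has, for each spare curve, a longitude with $x\ge0$. A point of three of the $U_j$ would contradict Lemma~\ref{longitudes}(2), using a spare curve in the fourth group.

Using three spare curves instead shows that $x\le2$ on all $a_j'$--longitudes. A contactomorphism $\varphi$ representing an element of $\Gamma_0$ takes $a_j'$--longitudes for $E$ to $a_j'$--longitudes for $\varphi(E)$. It preserves changes in self-linking, so it alters $x$ by a constant. Applying the bound to all powers of $\varphi$ shows that this constant is zero.
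\end{proof}

The nerve of this cover is thus contained in the complete graph $\Delta$ on the vertices $0,1,2,3$. A path in $\D$ with both ends in $U_0$ determines an element of $\pi_1(\Delta,0)$, by recording a sequence of sets $U_j$ that successively cover it. This element is unchanged by homotopies that keep the ends in $U_0$.

Fix $E_*\in\D_{\sigma_0}\subset U_0$. For $[\varphi]\in\Gamma_0$, let $h[\varphi]$ be the element determined by a path from $E_*$ to $\varphi(E_*)$. It is independent of the path because $\D$ is simply connected. It is unchanged by a contact isotopy $\varphi_t$, because $\varphi_t(E_*)$ stays in $U_0$. Since $\varphi$ preserves each $U_j$, we obtain a homomorphism
\[
h\colon\Gamma_0\to\pi_1(\Delta,0).
\]

By Lemma~\ref{cover}, $h$ can be read from chains. Suppose $\sigma_0,\dots,\sigma_n$ is a chain with $\varphi(E_*)\in\D_{\sigma_n}$, and $j_k$ is held in $\sigma_k$. Then
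\begin{equation}\label{compute}
h[\varphi]\ \text{ is the edge loop }\ 0=j_0,\,j_1,\,\dots,\,j_n,\,0.
\end{equation}

\subsection{The image of $h$}

Summing the numbers $d(i,j)$ along edge loops defines a homomorphism $d\colon\pi_1(\Delta,0)\to\Z$.

\begin{proposition}\label{upper}
The image of $h$ lies in the kernel of $d$.
\end{proposition}

\begin{proof}
Given $[\varphi]\in\Gamma_0$, use Theorem~\ref{structure} to find a chain with $\varphi(E_0)\in\D_{\sigma_n}$. Let $K\subset S^3$ be the part of the link of $\sigma_n$ corresponding to $K_0$. The image under $\varphi$ of the exterior of $K_0$ lies in this $S^3$, and its complement consists of solid tori around the components of $K$.

These solid tori are tight by $(*)$. Each has two dividing curves of integer slope, because $\varphi$ preserves meridians. So they are standard neighborhoods of a link $K'$, and $K$ is a stabilization of $K'$. The map $\varphi$ extends over them to a contactomorphism taking $K_0$ to $K'$.

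Mode $j_n$ is good in $K$, so it is full in $K_0$. Hence $j_n=0$. No positive stabilization separates $K$ from $K'$ on $P$ or on mode $0$, so this mode has the same level in $K$ as in $K_0$. By Lemma~\ref{held}(2) and \eqref{compute}, the change in level along the chain is $d(h[\varphi])$. So this number is zero.
\end{proof}

Let $a$ be the edge loop $0,1,2,0$ and let $b$ be the edge loop $0,1,2,3,1,0$. Then $d(a)=1$ and $d(b)=0$.

\begin{proposition}\label{lower}
The image of $h$ contains $a^nba^{-n}$ for every $n\ge0$.
\end{proposition}

\begin{proof}
Write $\mathbf 1=(1,1,1,1)$. Say that a position is \emph{at rest at $j$} if its gates are $C_{\mathbf 1-e_j}$ and $S^{(i)}C_{e_i+e_j}$, and its trefoils are as in $\Pos_0$ with group $j$ in place of group $0$. By Lemma~\ref{gate}, this does not depend on the choice of $i\ne j$. Each $\Pos_n$ is at rest at $0$.

Suppose a position is at rest at $j$, and its mode $i$ is obtained from another link by the operation $S$. We can \emph{switch from $j$ to $i$} by four steps of the first kind.
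\begin{enumerate}
\item Remove $S$ from mode $i$ and $S^{(i)}$ from the second gate, passing the stabilizations to the hubs.
\item Apply $S^{(i)}$ to the first gate, using stabilizations from the hubs. By Lemma~\ref{gate} it becomes $S^{(j)}C_{\mathbf 1-e_i}$.
\item Remove $S^{(j)}$ from the first gate, passing the stabilizations to the hubs.
\item Apply $S$ to mode $j$ and $S^{(j)}$ to the second gate, using stabilizations from the hubs.
\end{enumerate}
The result is at rest at $i$. During the switch, first $j$ is held, then both $j$ and $i$, and then $i$.

We now list only the modes, omitting $P$. Start with $\Pos_n$, whose modes are $(L,SL_1,L_{23}^\flat)$. Switching from $0$ to $1$ and using \eqref{I1} gives
\begin{equation}\label{middle}
(L^\flat,\ L_1,\ SL_2\cup SL_3).
\end{equation}
Switching from $1$ to $2$ and using \eqref{I2} gives $(SL',L_1^\flat,L_2\cup SL_3)$. Switching from $2$ to $0$ and using \eqref{I3} and \eqref{shift} gives $\Pos_{n+1}$. So a sequence of steps with edge loop $a$ leads from $\Pos_n$ to $\Pos_{n+1}$.

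From \eqref{middle} we can instead switch from $1$ to $2$, from $2$ to $3$, and from $3$ to $1$. This returns us to \eqref{middle}, and undoing the first switch returns us to $\Pos_n$. So a sequence of steps with edge loop $b$ leads from $\Pos_n$ to itself.

Steps are reversible. We can therefore go from $\Pos_0$ to $\Pos_n$, around $b$, and back to $\Pos_0$. Realize these steps by a chain starting at $\sigma_0$. Its last decomposition is a contactomorphism $\varphi\colon M=M(\Pos_0)\to M$. It takes $E_0$ to an isotopic submanifold and respects labels and oriented meridians, so $[\varphi]\in\Gamma_0$. By \eqref{compute}, $h[\varphi]=a^nba^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have shown that $M$ is irreducible, that $\xi$ is tight, and that $\Gamma_0$ has finite index. The manifold is connected by the choice of classes.

Let $\widetilde\Delta$ be the infinite cyclic cover of $\Delta$ determined by $d$. By Proposition~\ref{upper}, $h(\Gamma_0)$ is a subgroup of the free group $\pi_1(\widetilde\Delta)$. The lift of $a^nba^{-n}$ is homologous to the lift of the triangle $1,2,3$ in the $n$th sheet, and these triangles are pairwise disjoint. A finitely generated subgroup of $\pi_1(\widetilde\Delta)$ is carried by a finite subgraph, so it cannot contain all of these loops. By Proposition~\ref{lower}, $h(\Gamma_0)$ is therefore free of infinite rank. Finally, a subgroup of finite index in a finitely generated group is finitely generated, so $\Gamma(M,\xi)$ is not finitely generated.
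\end{proof}

\end{document}
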